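\documentclass[12pt]{amsart}
\calclayout
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dia}{\mathrm{dia}}
\newcommand{\uu}{\mathsf u}
\newcommand{\Aa}{\mathsf A}
\newcommand{\HH}{\mathsf H}
\newcommand{\ee}{\mathsf e}
\newcommand{\OL}{{\Omega_L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\ }

\title[The first critical field of a macroscopic superconductor]{The first critical field of a macroscopic three-dimensional type-II superconductor}
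\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the first critical field of the three-dimensional magnetic Ginzburg--Landau energy, with a smooth pinning term, when the Ginzburg--Landau parameter $\kappa$ is fixed and the sample is large compared with the penetration depth. For every $\kappa$ above an absolute constant, it converges to $\sigma/\mathrm R$. Here $\sigma$ is the exact energy per unit flux of planar vortices, and $\mathrm R$ is a weighted Lipschitz constant of the magnetostatic potential on the surface of the sample. For a homogeneous ellipsoid with demagnetizing factor $N$, this is the classical law $(1-N)\sigma$. Below the threshold the global minimizer is unique and has no zeros. Just above it, vortices have positive density. The main step is an inequality showing that vortices do not bind to the nonlinear Meissner layer at the surface.
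\end{abstract}
\maketitle

\section{Introduction}

A type-II superconductor expels a weak magnetic field and admits a stronger one in the form of quantized vortex lines. Abrikosov \cite{Abr} identified the transition field of an infinite medium with the energy of a vortex per unit length and unit flux. In an actual sample the expelled field is distorted by the sample itself, and measurements are interpreted by multiplying Abrikosov's value by a demagnetizing correction \cite{Tin,Bra,PK}. Our purpose is to derive this rule, and its form for a general shape and a nonuniform material, from the \emph{Ginzburg--Landau energy}
\begin{equation}\label{GL}
GL(\uu,\Aa):=\frac12\int_\OL\Big(|\nabla_\Aa\uu|^2+\frac{\kappa^2}2(a_L-|\uu|^2)^2\Big)+\frac12\int_{\R^3}|\HH-H_\ex|^2 .
\end{equation}
The unit of length is the penetration depth, and the notation is as follows.
\begin{itemize}
\item The sample is $\OL:=L\Omega$, where $\Omega\subset\R^3$ is a smooth bounded domain whose closure is diffeomorphic to a closed ball, and $L$ is large.
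\item $\uu:\OL\to\C$ is the order parameter, $\Aa:\R^3\to\R^3$ is the vector potential, $\HH:=\curl\Aa$, and $\nabla_\Aa:=\nabla-i\Aa$.
\item The pinning term is $a_L(x):=a(x/L)$, with $a\in C^\infty(\overline\Omega,(0,1])$. The homogeneous model is $a\equiv1$.
\item The applied field is $H_\ex(x):=hH_0(x/L)$, with intensity $h\ge0$. The profile $H_0$ is smooth and divergence-free in $\R^3$. Its sources lie outside the sample, so $H_0=\nabla\psi_\ex$ in $\overline\Omega$. We assume that $\psi_\ex$ is not constant.
\item The Ginzburg--Landau parameter $\kappa\ge1/\sqrt2$ is \emph{fixed}.
\end{itemize}
We minimize over $H^1(\OL,\C)\times[A_\ex+H_{\curl}]$, where $A_\ex$ is a smooth potential of $H_\ex$ and $H_{\curl}:=\{A\in H^1_\loc(\R^3,\R^3):\curl A\in L^2\}$. The energy is unchanged by the gauge transformations $(\uu,\Aa)\mapsto(\uu e^{i\phi},\Aa+\nabla\phi)$. Minimizers exist, and their order parameter is continuous on $\overline\OL$ with $|\uu|\le1$. The \emph{first critical field} is
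\[
H_{c_1}(L):=\inf\{h\ge0:\ \text{some minimizer of $GL$ has a zero in }\overline\OL\}.
\]

\medskip
The rigorous theory of $H_{c_1}$ has been developed in a different regime, in which the sample is fixed and $\kappa\to\infty$. For two dimensions we refer to \cite{SS}. In three dimensions, after work of Alama, Bronsard and Montero \cite{ABM} and of Baldo, Jerrard, Orlandi and Soner \cite{BJOS}, Rom\'an \cite{Rom} proved that
\[
H_{c_1}=\frac{\log\kappa}{2\mathrm R_0}+O(\log\log\kappa),
\]
where $\mathrm R_0$ is the value of an \emph{isoflux problem} over curves. Rom\'an, Sandier and Serfaty \cite{RSS1,RSS2} refined the error when the optimal curve is unique and nondegenerate; numerical evidence indicates that this hypothesis can fail even for ellipsoids \cite{BLR}. With pinning, D\'iaz-Vera, Rom\'an and Yamamoto \cite{DRY} recently showed that minimizers have no zeros below the corresponding weighted threshold. Their paper is the starting point of the present one.

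In all these results the sample has the size of the penetration depth. In a typical experiment, by contrast, $\kappa$ is a material constant and the sample measures thousands of penetration depths. Vortex-free solutions and their local stability have been studied for such samples; see \cite{BH,BP,Pan} and the references there. To our knowledge, the field up to which they are \emph{global} minimizers has not been determined for any fixed $\kappa>1/\sqrt2$, even for a homogeneous ball.

\subsection{The bulk critical field and the Meissner layer}

For a positive weight $f$, in two or three dimensions, we set
\begin{gather*}
e_f(u,A):=\frac{f^2}2|\nabla_Au|^2+\frac{\kappa^2f^4}4(1-|u|^2)^2+\frac12|\curl A|^2,\\
j(u,A):=\ip{iu}{\nabla_Au},\qquad \mu(u,A):=\curl\big(j(u,A)+A\big),
\end{gather*}
where $\ip zw:=\operatorname{Re}(\bar zw)$. We write $e$ for $e_f$ when $f\equiv1$. The \emph{bulk critical field} is
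\begin{equation}\label{sigma}
\sigma=\sigma(\kappa):=\inf\frac{\int_{\R^2}e(u,A)}{\big|\int_{\R^2}\mu(u,A)\big|},
\end{equation}
where the infimum runs over planar configurations of finite energy with nonzero total vorticity. That total is $2\pi$ times the degree, so $\sigma=\inf_{d\ge1}E_d/(2\pi d)$, with $E_d$ the least energy in degree $d$. The infimum is expected to be attained at $d=1$ (see \cite{JT}, and \cite{Riv} for large $\kappa$), and $E_1$ is the energy of Abrikosov's radial vortex \cite{Riv,Mur}. We use neither fact.

At a flat surface, a parallel field of strength $H$ is screened by the \emph{Meissner layer} $(f_H,q_H)$. This is the solution on $(0,\infty)$ of
\begin{equation}\label{ode}
\begin{gathered}
-f''+q^2f=\kappa^2f(1-f^2),\qquad -q''+f^2q=0,\\
f'(0)=0,\qquad q'(0)=-H,\qquad f>0,\qquad 1-f,\ q\in H^2(0,\infty).
\end{gathered}
\end{equation}
Lemma~\ref{lem:profile} gives existence and uniqueness in the range we need. The field at depth $t$ is $-q_H'(t)$, and we write $Z_H:=H+q_H'$ for the part that has been screened.

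\subsection{Strong vortexlessness at fixed \texorpdfstring{$\kappa$}{kappa}}

The energy is of order $L^3$. A vortex line crossing the sample costs only order $L$, and a small loop costs order $1$, so a macroscopic limit cannot exclude zeros. The vortex lower bounds used as $\kappa\to\infty$ lose at least a constant in the line tension, which at fixed $\kappa$ is a fixed fraction of the answer. Finally, a vortex near the surface is attracted by its mirror image and by the depleted density $f_H^2$, and is repelled by the screening current \cite{BL}. If attraction prevailed at some depth, vortices would appear in the Meissner layer before they are favorable in the bulk.

We rule this out by proving that, for large fixed $\kappa$ and all $H<\sigma$, every configuration on the half-plane $\R^2_+:=\{x_1>0\}$ satisfies
\begin{equation}\label{intro:half}
\int_{\R^2_+}Z_H(x_1)\,\mu(u,A)\le\frac H\sigma\int_{\R^2_+}e_{f_H}(u,A).
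\end{equation}
The constant is the exact one from \eqref{sigma}, and the proof never locates a vortex. We cut the configuration at depth $t$, extend the deeper part to the whole plane, apply \eqref{sigma}, and average over $t$. The extension costs at most $1+o(1)$ times the tangential energy on the cut, as $\kappa\to\infty$. This is exactly borderline for \eqref{intro:half}. The missing margin comes from reparametrizing the depth variable before applying \eqref{sigma}, and, very close to the surface, from Bogomolny's pointwise inequality \cite{Bog}.

\subsection{Main results}

Let $\phi_0$ be the harmonic function in $\R^3\setminus\overline\Omega$ that vanishes at infinity and satisfies $(H_0+\nabla\phi_0)\cdot\nu=0$ on $\partial\Omega$, where $\nu$ is the outer normal. Then $H_0+\nabla\phi_0$ is the field around a perfect diamagnet, and its potential on the surface is
\[
\psi:=(\psi_\ex+\phi_0)|_{\partial\Omega}.
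\]
Let $d_a(y,y')$ be the infimum of $\int_\Gamma a\,ds$ over curves $\Gamma\subset\overline\Omega$ joining $y$ to $y'$. With $\nabla_\tau$ the tangential gradient, define
\begin{equation}\label{RM}
\mathrm R:=\sup_{y\ne y'\in\partial\Omega}\frac{|\psi(y)-\psi(y')|}{d_a(y,y')},\qquad
\mathrm M:=\max_{\partial\Omega}\frac{|\nabla_\tau\psi|}a .
\end{equation}
The first quantity is the isoflux ratio of this regime. Letting $y'\to y$ shows that $\mathrm M\le\mathrm R<\infty$. Also $\mathrm M>0$: if $\psi$ were a constant $c$, then $\phi_0$ and $c-\psi_\ex$ would join into a nonconstant entire harmonic function vanishing at infinity.

\begin{theorem}[The first critical field]\label{thm:main}
There is an absolute constant $\kappa_0$ such that, for every $\kappa\ge\kappa_0$ and all $\Omega$, $a$, $H_0$ as above,
\[
\lim_{L\to\infty}H_{c_1}(L)=\frac{\sigma(\kappa)}{\mathrm R}.
\]
\end{theorem}

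\begin{remark}
Let $\Omega$ be an ellipsoid, let $a\equiv1$, and let $H_0$ be the unit vector along a principal axis with demagnetizing factor $N$. The classical solution of the exterior problem gives $\psi(y)=H_0\cdot y/(1-N)$ up to a constant. Hence $\mathrm R=1/(1-N)$ and
\[
H_{c_1}(L)\to(1-N)\,\sigma(\kappa).
\]
For a ball the limit is $\frac23\sigma(\kappa)$.
\end{remark}

The next two results describe the two sides of the threshold and apply to every $\kappa\ge1/\sqrt2$. Set
\[
\sigma_*:=\sigma\ \text{ if }\kappa\ge\kappa_0,\qquad \sigma_*:=\tfrac12\ \text{ if }\kappa<\kappa_0 .
\]

\begin{theorem}[Uniqueness and strong vortexlessness]\label{thm:below}
Let $h_1<\min\{\sigma/\mathrm R,\sigma_*/\mathrm M\}$. There are $L_0,C,c>0$ such that, for $L\ge L_0$ and $0\le h\le h_1$, the minimizer $(\uu,\Aa)$ of $GL$ is unique up to gauge and satisfies $|\uu|\ge c$ on $\overline\OL$. More precisely,
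\begin{equation}\label{profile}
\Big||\uu(x)|-\sqrt{a_L(x)}\,f_{H(y)}\big(\sqrt{a(y)}\,t\big)\Big|\le CL^{-1/8}\qquad\text{for all }x\in\overline\OL,
\end{equation}
where $Ly$ is a point of $\partial\OL$ nearest to $x$, $t:=|x-Ly|$, and $H(y):=h|\nabla_\tau\psi(y)|/a(y)$.
\end{theorem}

\begin{theorem}[Flux penetration]\label{thm:above}
Fix $h\ge0$ and let $(\uu,\Aa)$ be minimizers of $GL$. As $L\to\infty$:
\begin{enumerate}[leftmargin=*,label=\normalfont(\alph*)]
\item If $h\mathrm R<\sigma$, then $\int_\OL|\HH|^2+(a_L-|\uu|^2)^2=o(L^3)$.
\item If $h\mathrm R>\sigma$, then $\liminf L^{-3}\int_\OL|\HH|>0$.
\item There is an absolute constant $c_0>0$ such that, if $\sigma<h\mathrm R\le c_0\sqrt\kappa$, then
\[
\liminf L^{-3}\big|\{x\in\OL:\dist(x,\uu^{-1}(0))\le1\}\big|>0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We have not computed $\kappa_0$, and we do not prove Theorem~\ref{thm:main} in the whole type-II range. For $\kappa<\kappa_0$, the value $\sigma/\mathrm R$ is still the exact threshold for macroscopic flux. If in addition $\mathrm R\ge2\sigma\mathrm M$, minimizers are vortex-free below it. If $\mathrm R<2\sigma\mathrm M$, we cannot exclude vortices for $1/(2\mathrm M)\le h<\sigma/\mathrm R$.
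\end{remark}

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} gathers elementary facts. Section~\ref{sec:tools} contains the planar estimates, including \eqref{intro:half}. In Section~\ref{sec:meissner} we build an approximate Meissner state and prove coercivity around it. Theorem~\ref{thm:below} is proved in Section~\ref{sec:below}, and Theorems~\ref{thm:above} and~\ref{thm:main} in Section~\ref{sec:above}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C_*$ denotes absolute constants. Constants $C$ and $c$ may depend on $\kappa,\Omega,a,H_0$ and on the range of $h$, but never on $L$. We write $H_c:=\kappa/\sqrt2\ge\frac12$.

\subsection{Vorticity and gauge choices}

In the plane, with $D_k:=\partial_k-iA_k$, we have
\[
\mu=2\ip{iD_1u}{D_2u}+(1-|u|^2)\curl A .
\]
Split $e=e^\perp+e^\top$, where
\[
e^\perp:=\tfrac12|D_1u|^2+\tfrac12|\curl A|^2,\qquad e^\top:=\tfrac12|D_2u|^2+\tfrac{\kappa^2}4(1-|u|^2)^2 .
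\]
Since $\kappa^2\ge\frac12$, the Cauchy--Schwarz inequality gives the Bogomolny bounds
\begin{equation}\label{bog}
|\mu|\le4\sqrt{e^\perp e^\top}\le2e,\qquad f^2|\mu|\le2e_f .
\end{equation}
In three dimensions each component of $\mu$ is the vorticity of the restriction to the orthogonal planes, so $|\mu|\le2e$ there too. From \eqref{bog}, and from testing \eqref{sigma} with $u=\min\{\kappa|x|,1\}x/|x|$ and $A=\min\{|x|^2,1\}x^\perp/|x|^2$, we get
\begin{equation}\label{sigmabounds}
\tfrac12\le\sigma\le C_*\log(2+\kappa).
\end{equation}

A \emph{configuration} on an open set $U\subset\R^2$ is a pair $(u,A)$ such that $u$ is bounded, $\nabla u$ and $A$ are square integrable on bounded subsets of $U$, and $\int_Ue<\infty$. This is the class used in \eqref{sigma}. Suppose $U=I\times J$ is a product of intervals. Then $A$ differs from $(0,\int^{x_1}\curl A)$ by a gradient, so we may pass to the \emph{axial gauge} $A_1=0$. For almost every $t\in I$, the trace $(\gamma,\beta):=(u,A_2)(t,\cdot)$ then has finite energy
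\begin{equation}\label{P}
P=\int_J\tfrac12|\gamma'-i\beta\gamma|^2+\tfrac{\kappa^2}4(1-|\gamma|^2)^2=\int_Je^\top(t,x_2)\,dx_2 .
\end{equation}
Two configurations in the axial gauge, on opposite sides of $\{x_1=t\}$ and with the same trace there, join into one configuration.

Let $P_S$ be the part of \eqref{P} carried by an interval $S$. If $|S|\ge1/(\sqrt2\kappa)$, then with $\rho:=|\gamma|$,
\begin{equation}\label{sup}
\sup_S(1-\rho)^2\le\frac1{|S|}\int_S(1-\rho)^2+2\int_S|1-\rho||\rho'|\le\frac{9P_S}\kappa .
\end{equation}

In three dimensions we use two standard facts. A divergence-free field in $L^2(\R^3)$ is orthogonal to all gradients in $L^2(\R^3)$. It is also the curl of a divergence-free $A\in H^1_\loc$ with $\|A\|_{L^6}\le C_*\|\curl A\|_{L^2}$. Since $\OL$ is simply connected, the second fact and a gauge transformation give the following.
\begin{itemize}
\item[(E)] Let $A\in H^1(\OL,\R^3)$, and let $\HH\in H_\ex+L^2(\R^3)$ be a divergence-free extension of $\curl A$. Then $A$ extends to an element of $A_\ex+H_{\curl}$ whose curl is $\HH$.
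\end{itemize}

\subsection{A priori bounds for the Meissner layer}

\begin{lemma}\label{lem:ode}
Let $(f,q)$ solve \eqref{ode} with $0<H<H_c$. Set $B:=-q'$ and $\lambda:=\sqrt{1-H/H_c}$. Then $q$ and $B$ are positive and decreasing, and
\begin{equation}\label{odebounds}
0\le1-f^2\le B/H_c,\qquad\lambda q\le B\le q .
\end{equation}
In particular $f\ge\lambda$ and $q(t)\le(H/\lambda)e^{-\lambda t}$. If $H=0$, the only solution is $(1,0)$.
\end{lemma}

\begin{proof}
The function $qq'$ has derivative $q'^2+f^2q^2$ and tends to $0$. If $H=0$, this forces $q=0$, and then $f=1$ by the maximum principle. If $H>0$, it gives $qq'<0$ everywhere. Hence $q>0$, $B>0$ and $B'=-f^2q<0$. The maximum principle gives $f\le1$.

The system has the first integral
\[
f'^2+B^2=f^2q^2+H_c^2(1-f^2)^2 .
\]
Let $k:=B-H_c(1-f^2)$, so that $k'=f(2H_cf'-fq)$. Where $k<0$, the first integral gives $|f'|>fq$, and hence $k'\ne0$ because $2H_c\ge1$. It also gives $k(0)\ge0$. Since $k\to0$ at infinity and $k$ has no negative minimum, $k\ge0$. Thus $\lambda\le f\le1$.

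Finally, $(B^2-s^2q^2)'=2qq'(f^2-s^2)$ for every constant $s$. Integrating from infinity with $s=\lambda$ and with $s=1$ gives $\lambda q\le B\le q$.
\end{proof}

\subsection{Extension of the surface potential}

\begin{lemma}\label{lem:cal}
For every $\mathrm R'>\mathrm R$, the function $\psi$ has an extension $\widetilde\psi\in C^\infty(\overline\Omega)$ that satisfies $|\nabla\widetilde\psi|\le\mathrm R'a$ and is constant along the normals near $\partial\Omega$.
\end{lemma}

\begin{proof}
McShane's extension $\psi_1(x):=\min_{y\in\partial\Omega}(\psi(y)+\mathrm R\,d_a(x,y))$ satisfies $|\nabla\psi_1|\le\mathrm Ra$. Let $s:=\dist(\cdot,\partial\Omega)$, and let $\psi_2$ be the extension of $\psi$ that is constant along the normals. Fix $\eta>0$. Since $\mathrm M\le\mathrm R$, we have $|\nabla\psi_2|\le(\mathrm R+\eta)a$ in a collar $\{s<s_0\}$. There we also have $|\psi_1-\psi_2|\le Cs$.

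Take a logarithmic cutoff $\chi(s)\in[0,1]$ that vanishes near $0$, equals $1$ for $s\ge s_0/2$, and satisfies $s|\chi'|\le\eta$. The gradient of $\chi\psi_1+(1-\chi)\psi_2$ is bounded by $(\mathrm R+C\eta)a$. To conclude, take $\eta$ small and replace $\psi_1$ by a sufficiently fine mollification on the compact set $\supp\chi(s)\subset\Omega$.
\end{proof}

\section{Line-tension tools}\label{sec:tools}

Everything in this section is two-dimensional. We begin with an extension result in the spirit of Luckhaus's lemma \cite{Luc}. Its essential feature is that the constant tends to $1$ as $\kappa\to\infty$.

\begin{lemma}[Extension of a trace]\label{lem:ext}
Let $J$ be an interval of length at least $1$, possibly unbounded, and let $(\gamma,\beta)$ be a trace on $J$ with finite energy $P$. There is a configuration on $(0,\infty)\times J$, in the axial gauge and with this trace at $x_1=0$, such that
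\[
\int(e+\sigma|\mu|)\le\theta P,\qquad\theta:=1+C_*\sigma\kappa^{-1/5}.
\]
Its energy density vanishes for large $x_1$. It has bounded support if the integrand in \eqref{P} does.
\end{lemma}

\begin{proof}
After a gauge transformation depending only on $x_2$, we may assume $\beta=0$.

\step1{A trace of modulus one}
Set $\Theta:=\kappa^{3/5}/50$ and $\ell:=\min\{1,\pi^2/(2\Theta)\}$. Divide $J$ into intervals $S$ with lengths in $[\ell,2\ell]$. Call $S$ good if $P_S\le\Theta$, and bad otherwise. By \eqref{sup}, on a good interval
\[
(1-|\gamma|)^2\le\tfrac9{50}\kappa^{-2/5}\le\tfrac14 .
\]
We define a continuous map $e^{i\varphi}:J\to\mathbb S^1$. On good intervals and at all endpoints it equals $\gamma/|\gamma|$, with the value $1$ at an endpoint where $\gamma=0$. On a bad interval it follows a shortest arc at constant speed.

On a good interval, $\frac12\int_S\varphi'^2\le(\min_S|\gamma|)^{-2}P_S$. On a bad one, $\frac12\int_S\varphi'^2\le\pi^2/(2\ell)$. This last number equals $\Theta<P_S$ when $\ell<1$, which holds for all $\kappa$ above an absolute constant. For the other values of $\kappa$ it is at most $C_*\Theta$. Therefore
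\begin{equation}\label{phi}
\frac12\int_J\varphi'^2\le(1+C_*\kappa^{-1/5})P .
\end{equation}
The bad intervals have total length at most $2\ell P/\Theta\le C_*\kappa^{-6/5}P$. Hence the function $W:=|1-|\gamma|^2|+2\cdot\mathbf 1_{\rm bad}$ satisfies $\int_JW^2\le C_*\kappa^{-6/5}P$.

\step2{Interpolation at the core scale}
For $0<x_1<1/\kappa$, put
\[
u:=(1-\kappa x_1)\gamma+\kappa x_1e^{i\varphi},\qquad A:=0 .
\]
On good intervals $|u|$ lies between $|\gamma|$ and $1$, and everywhere $|u|\le\max\{|\gamma|,1\}$. Thus $|1-|u|^2|\le W$. Also $|\partial_1u|\le\kappa W$ and $|\partial_2u|\le|\gamma'|+|\varphi'|$. The energy of this strip is at most
\[
C_*\kappa\int_JW^2+C_*\kappa^{-1}P\le C_*\kappa^{-1/5}P,
\]
and by \eqref{bog} the same bound holds for $\int|\mu|$.

\step3{Screening of the current}
The function $g(s)=e^{-s}$ has $\int_0^\infty g^2+g'^2=1$. So we can choose a compactly supported Lipschitz $g$ with $g(0)=1$ and $\int_0^\infty g^2+g'^2\le1+\kappa^{-1/5}$. For $x_1=\kappa^{-1}+s$ with $s>0$, put
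\[
u:=e^{i\varphi(x_2)},\qquad A:=\big(0,(1-g(s))\varphi'(x_2)\big).
\]
Here $|u|=1$ and $D_1u=0$, so $\mu=0$, while $e=\frac12(g^2+g'^2)\varphi'^2$. The lemma follows from \eqref{phi}, Step 2 and $\sigma\ge\frac12$.
\end{proof}

For a configuration on $\R^2_+$, let $T(t)$, $P(t)$ and $m(t)$ be the integrals of $e^\perp$, $e^\top$ and $\mu$ over the line $\{x_1=t\}$. By \eqref{bog},
\begin{equation}\label{bogline}
|m|\le4\sqrt{TP}.
\end{equation}
If $x_1$ is regarded as time, $T$ and $P$ are kinetic and potential energies. The next lemma uses the classical Jacobi--Maupertuis reparametrization.

\begin{lemma}[Cutting along a line]\label{lem:cut}
For almost every $t>0$,
\[
\sigma\Big|\int_t^\infty m\Big|\le\int_t^\infty2\sqrt{TP}+\theta P(t).
\]
\end{lemma}

\begin{proof}
Work in the axial gauge, and let $\omega:(t,\infty)\to[1/N,N]$ be measurable. Regard $(u,A_2)$ as a function of $x_2$ and of the new variable $s=\int_t^{x_1}\omega$. This gives a configuration on $\{s>0\}$ with the same trace, with total vorticity $\int_t^\infty m$, and with energy $\int_t^\infty(T/\omega+\omega P)$. Extend it to $\{s<0\}$ by the mirror image of the configuration in Lemma~\ref{lem:ext}. Then \eqref{sigma} gives
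\[
\sigma\Big|\int_t^\infty m\Big|\le\int_t^\infty\Big(\frac T\omega+\omega P\Big)+\theta P(t).
\]
Choose $\omega$ to minimize the integrand pointwise. The integrand is then at most $T+P$, and it decreases to $2\sqrt{TP}$ as $N\to\infty$.
\end{proof}

We now fix $\kappa_0$. Set
\[
\eta:=\max\big\{3\sigma/H_c,\ \theta(1-\sigma/H_c)^{-1/2}-1\big\}.
\]
By \eqref{sigmabounds}, $\eta=O(\kappa^{-1/5}\log\kappa)$ as $\kappa\to\infty$. We choose $\kappa_0$ so that, for all $\kappa\ge\kappa_0$,
\begin{equation}\label{kappa0}
\sigma<H_c,\qquad\eta\le\tfrac1{80},\qquad4\sigma\eta\le1,\qquad\sigma<c_0\sqrt\kappa .
\end{equation}
Here $c_0$ is the absolute constant of Theorem~\ref{thm:above}, whose proof does not involve $\kappa_0$. Note that $\sigma_*\le H_c$ for every $\kappa$.

\begin{prop}[Vortices do not bind to the surface]\label{prop:half}
Let $(f,q)$ solve \eqref{ode} with $0\le H<\sigma_*$, and let $Z:=H+q'$. Every configuration on $\R^2_+$ satisfies
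\begin{equation}\label{half}
\Big|\int_{\R^2_+}Z\mu\Big|\le\frac H{\sigma_*}\int_{\R^2_+}e_f ,
\end{equation}
where $f$ and $Z$ are regarded as functions of $x_1$.
\end{prop}

\begin{proof}
Assume $H>0$, and set $w:=f^2$ and $\zeta:=Z/H=1-B/H$. By \eqref{odebounds},
\[
0\le Z\le H-H_c(1-w)\le Hw .
\]
So \eqref{bog} gives $|Z\mu|\le2He_f$, which settles the case $\kappa<\kappa_0$. From now on let $\kappa\ge\kappa_0$.

\step1{Bounds on the weights}
The function $\zeta$ increases from $0$ to $1$. By \eqref{odebounds}, $1-w\le(\sigma/H_c)(1-\zeta)$ and $\zeta'=wq/H\le(1-\zeta)/\lambda$. By the definition of $\eta$, it follows that
\begin{equation}\label{weights}
w^3\ge1-\eta(1-\zeta),\qquad\theta\zeta'\le(1+\eta)(1-\zeta).
\end{equation}
Since $w\le1$, we have $e_f\ge we^\perp+w^2e^\top$. It therefore suffices to prove
\begin{equation}\label{goal}
\sigma\Big|\int_0^\infty\zeta m\Big|\le\int_0^\infty(wT+w^2P).
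\end{equation}

\step2{Averaging over the cuts}
Set
\[
G(s):=s-\tfrac15s(10\eta-s)_+,\qquad\chi:=G(\zeta),\qquad\Lambda:=\chi+2\sigma(\zeta-\chi).
\]
Then $\chi(0)=0$, $\chi'\ge0$ and $0\le\zeta-\chi\le2\eta\zeta$. We estimate $\int\chi m$ by integrating Lemma~\ref{lem:cut} against $\chi'(t)\,dt$, and $\int(\zeta-\chi)m$ by \eqref{bogline}. This gives
\[
\sigma\Big|\int_0^\infty\zeta m\Big|\le\int_0^\infty\big(2\Lambda\sqrt{TP}+\theta\chi'P\big)
\le\int_0^\infty\Big(wT+\frac{\Lambda^2+\theta\chi'}wP\Big).
\]
Thus \eqref{goal} holds if $\Lambda^2+\theta\chi'\le w^3$. By \eqref{weights}, this follows from
\begin{equation}\label{scalar}
\Lambda^2+\big((1+\eta)G'(\zeta)+\eta\big)(1-\zeta)\le1 .
\end{equation}

\step3{Proof of \eqref{scalar}}
If $\zeta>10\eta$, then $\Lambda=\zeta$ and $G'=1$. The left-hand side is
\[
\zeta^2+(1+2\eta)(1-\zeta)\le\zeta^2+(1+\zeta)(1-\zeta)=1 .
\]
If $\zeta<10\eta$, then \eqref{kappa0} gives $\Lambda\le(1+4\sigma\eta)\zeta\le2\zeta$, so $\Lambda^2\le40\eta\zeta\le\zeta/2$. Moreover $G'(\zeta)=1-2\eta+\frac25\zeta$, so
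\[
(1+\eta)G'(\zeta)+\eta=1-2\eta^2+\tfrac25(1+\eta)\zeta\le1+\zeta/2 .
\]
The left-hand side of \eqref{scalar} is then at most $\zeta/2+(1+\zeta/2)(1-\zeta)\le1$.
\end{proof}

To pass to three dimensions we need to insert slowly varying cutoffs in \eqref{sigma} and \eqref{half}. For this purpose the size of $\theta$ does not matter.

\begin{lemma}[Localization]\label{lem:loc}
Let $\mathcal U$ be $\R^2$ or $\R^2_+$. Let $g:=\vartheta e_f-Z\mu$, where $0<\vartheta\le1$ is a constant and $0<f\le1$, $|Z|\le\sigma$ are functions on $\mathcal U$. Assume that $\int_{\mathcal U}g\ge0$ for every configuration on $\mathcal U$. Let $d\ge1$, and let $\chi:\overline{\mathcal U}\to[0,1]$ have compact support and Lipschitz constant at most $d^{-2}$. Then every configuration on $U:=\{x\in\mathcal U:\dist(x,\supp\chi)<2d\}$ satisfies
\[
\int\chi g\ge-\frac{C(\kappa)}d\int_Ue .
\]
\end{lemma}

\begin{proof}
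By \eqref{bog}, $|g|\le Ce$. For $k\in\Z$, let $\tau_k(s):=(1-|s/d-k|)_+$ and $J_k:=\{\tau_k>0\}$. All sets below are intersected with $\mathcal U$.

First take a configuration on $\R\times J_l$. For almost every $s\in(0,1)$, restrict it to the strip $\{\tau_l(x_2)>s\}$ and extend it across the two bounding lines. Here we use Lemma~\ref{lem:ext} with the coordinates exchanged. By the hypothesis, the integral of $g$ over the strip is at least $-C$ times the integral of $e$ over those lines. Integrating in $s$ gives
\begin{equation}\label{strip}
\int\tau_l(x_2)g\ge-\frac Cd\int_{\R\times J_l}e .
\end{equation}

Next take a configuration on $J_k\times J_l$. Restrict it to $\{\tau_k(x_1)>s\}$, extend it to $\R\times J_l$ by Lemma~\ref{lem:ext}, and apply \eqref{strip}. We get
\[
\int_{\{\tau_k(x_1)>s\}}\tau_l(x_2)g\ge-\frac Cd\int_{J_k\times J_l}e-C\int_{\{\tau_k=s\}\times J_l}e\,dx_2 .
\]
Integrating in $s$ gives $\int\tau_k(x_1)\tau_l(x_2)g\ge-Cd^{-1}\int_{J_k\times J_l}e$.

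Multiply by $\chi(kd,ld)$ and sum over the grid points in $\overline{\mathcal U}$. The squares that contribute lie in $U$ and have bounded overlap. The function $\sum\chi(kd,ld)\tau_k(x_1)\tau_l(x_2)$ differs from $\chi$ by at most $2/d$, and the lemma follows.
\end{proof}

The last lemma of this section will be used to detect zeros above the threshold.

\begin{lemma}[Discs without zeros]\label{lem:disc}
If $(u,A)$ is smooth on the closed unit disc $\overline{\mathbb D}$ and $u$ does not vanish there, then
\[
\Big|\int_{\mathbb D}\mu\Big|\le C_*\kappa^{-1/2}E,\qquad E:=\int_{\mathbb D}e+\int_{\partial\mathbb D}e .
\]
\end{lemma}

\begin{proof}
Note that $|1-|u|^2|\,|\nabla_Au|\le C_*\kappa^{-1}e$. Since $u\ne0$, we have $\mu=\curl((1-|u|^{-2})j)$. If $|u|\ge\frac12$ on $\partial\mathbb D$, Stokes' theorem therefore gives the bound $C_*\kappa^{-1}E$.

Otherwise \eqref{sup}, applied along $\partial\mathbb D$, gives $E\ge\kappa/36$. Using $|u|\le1+|1-|u|^2|$, we obtain
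\[
\Big|\int_{\mathbb D}\mu\Big|\le\int_{\mathbb D}|\curl A|+\int_{\partial\mathbb D}|j|\le C_*\big(\sqrt E+\kappa^{-1}E\big)\le C_*\kappa^{-1/2}E .\qedhere
\]
\end{proof}

\section{The Meissner state approximation}\label{sec:meissner}

\subsection{Smooth dependence of the layer}

The surface field may vanish at some points, so we treat it as a vector. For $Q:(0,\infty)\to\R^3$ and $p\in\R^3$, consider
\begin{equation}\label{vode}
-f''+|Q|^2f=\kappa^2f(1-f^2),\quad-Q''+f^2Q=0,\quad f'(0)=0,\quad Q'(0)=-p,
\end{equation}
with $f>0$ and $(1-f,Q)\in H^2$. Let $\mathcal S$ be the space of smooth functions on $[0,\infty)$ that decay, together with all derivatives, faster than any power.

\begin{lemma}\label{lem:profile}
For $|p|<\sigma_*$, problem \eqref{vode} has a unique solution, and $p\mapsto(1-f,Q)$ is smooth with values in $\mathcal S$. The linearized system
\begin{equation}\label{lin}
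\begin{aligned}
-g''+\big(|Q|^2+\kappa^2(3f^2-1)\big)g+2fQ\cdot V&=S_1,\\
-V''+f^2V+2fgQ&=S_2
\end{aligned}
\end{equation}
has a unique solution in $\mathcal S$ for all sources in $\mathcal S$ and all Neumann data. This solution depends smoothly on $p$ and on the data.
\end{lemma}

\begin{proof}
For any solution of \eqref{vode}, the components of $Q$ orthogonal to $p$ vanish, as one sees by testing their equation with themselves. So $Q=q\xi$, where $\xi$ is a unit vector with $p=|p|\xi$ and $(f,q)$ solves \eqref{ode} with $H=|p|$. Writing $g=fv$, the quadratic form of \eqref{lin} is
\begin{equation}\label{form}
\int_0^\infty\big(f^2v'^2+2\kappa^2f^4v^2+|V'|^2+f^2|V|^2\big)+4\int_0^\infty f^2q\,v\,V\cdot\xi .
\end{equation}
For smooth compactly supported $v$, $V$, $\chi$, apply \eqref{half} to
\[
u=1+s\,v(x_1)\chi(x_2),\qquad A=\big(0,\ s\,V(x_1)\cdot\xi\,\chi(x_2)\big).
\]
Here $\mu=\partial_1((1-u^2)A_2)$, $Z(0)=0$ and $Z'=f^2q$. Divide by $s^2$, let $s\to0$, and then let $\|\chi'\|_{L^2}/\|\chi\|_{L^2}\to0$. We find that the second term of \eqref{form} is, in absolute value, at most $H/\sigma_*$ times the first. Hence the form is coercive on $H^1$, and the linearized Neumann problem is invertible in $H^2$.

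It follows that the map sending a solution to its datum $p$ is a local diffeomorphism into the ball $\{|p|<\sigma_*\}$. By the lower bound on $f$ and the exponential decay in Lemma~\ref{lem:ode}, this map is proper, so it is a covering. It has one sheet because $p=0$ has one preimage. This gives existence, uniqueness and smoothness in $H^2$.

The solution lies in $\mathcal S$ by Lemma~\ref{lem:ode} and the equations. To treat \eqref{lin}, test it with its solution times truncations of $(1+st)^{2k}$, with $s$ small depending on $k$. Coercivity then bounds the solution in $\mathcal S$ in terms of the data, locally uniformly in $p$. Each derivative with respect to $p$ solves a system of the form \eqref{lin}, and the remaining claims follow by induction.
\end{proof}

\subsection{Construction of the approximation}

For the rest of this section and in Section~\ref{sec:below}, let $h_1$ be as in Theorem~\ref{thm:below}. Choose $\mathrm R'>\mathrm R$ and $\vartheta\in(0,1)$ with
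\begin{equation}\label{vartheta}
h_1\mathrm R'\le\vartheta\sigma,\qquad h_1\mathrm M\le\vartheta\sigma_*,
\end{equation}
and let $\widetilde\psi$ be given by Lemma~\ref{lem:cal}. All estimates are uniform in $h\in[0,h_1]$.

Let $n:=-\nu$ and $\delta:=1/L$. Near $\partial\OL$ we use the coordinates $x=Ly+tn(y)$, with $y\in\partial\Omega$. Let $\xi(y)$ be the unit direction of $\nabla_\tau\psi(y)$, or any unit tangent vector where this gradient vanishes. With $a=a(y)$ and $H=H(y)$, define
\begin{equation}\label{order0}
\begin{gathered}
f^0:=\sqrt a\,f_H(\sqrt a\,t),\qquad Q^0:=\sqrt a\,q_H(\sqrt a\,t)\,n\times\xi,\\
K^0:=n\times\partial_tQ^0=-a\,q_H'(\sqrt a\,t)\,\xi .
\end{gathered}
\end{equation}
These are rescalings of the solution of \eqref{vode} with $p=h\,n\times\nabla_\tau\psi/a$. Hence $g^0:=f^0-\sqrt{a(y)}$, $Q^0$ and $K^0$ are smooth functions of $(y,h)$ with values in $\mathcal S$. Also $K^0(y,0)=h\nabla_\tau\psi(y)$.

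\begin{prop}\label{prop:approx}
For large $L$ there are a smooth function $f$ and smooth vector fields $Q,Y$ on $\overline\OL$, an extension $A^0\in A_\ex+H_{\curl}$ of $Q$, and a gradient $\nabla\Phi\in L^2(\R^3)$, with the following properties.
\begin{enumerate}[leftmargin=*,label=\normalfont(\roman*)]
\item $\partial_\nu f=0$ and $Y\times\nu=0$ on $\partial\OL$.
\item $f\ge c$, $\|f\|_{C^1}+\|Q\|_{C^1}\le C$, and, uniformly in $\OL$,
\[
f=\sqrt{a_L}+g^0(y,t)+O(\delta),\qquad Y=h\nabla\widetilde\psi(\delta x)-K^0(y,t)+O(\delta).
\]
\item The residuals
\begin{gather*}
r_1:=-\Delta f+|Q|^2f-\kappa^2f(a_L-f^2),\qquad r_2:=\curl Y-f^2Q\qquad\text{in }\OL,\\
r_3:=\curl A^0-H_\ex-\nabla\Phi+Y\mathbf 1_\OL\qquad\text{in }\R^3
\end{gather*}
satisfy $\|r_k\|_{L^\infty}\le C\delta^2$ and $\|r_k\|_{L^2}^2\le C\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
We use a boundary layer expansion with two terms.

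\step1{The ansatz}
We look for
\[
f=\sqrt{a_L}+g^0+\delta g^1,\qquad Q=Q^0+\delta Q^1,\qquad K=K^0+\delta K^1,
\]
with $g^1,Q^1,K^1$ smooth in $(y,h)$ with values in $\mathcal S$. Each layer term is multiplied by a fixed cutoff in $\delta t$, equal to $1$ near $0$ and supported in a collar of $\partial\Omega$. This cutoff produces errors smaller than any power of $\delta$.

On $\partial\OL$, the normal component of a curl involves only tangential derivatives. Thus $n\cdot\curl Q=\delta b^0(y)+\delta^2b^1(y)$, where $b^k$ is the surface curl of the tangential part of $Q^k(\cdot,0)$. Let $\phi_{k+1}$ be the decaying harmonic function outside $\Omega$ with $\partial_n\phi_{k+1}=b^k$. Note that $\phi_1$ is already determined by \eqref{order0}.

\step2{The corrector}
On functions of $(y,t)$ we have $\nabla=n\partial_t+\delta\nabla'$, where $\nabla'$ is a first-order operator in $y$ with coefficients smooth in $(y,\delta t)$. Also $\Delta\sqrt{a_L}=O(\delta^2)$. Expand the three expressions
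\begin{equation}\label{three}
r_1,\qquad\curl K+f^2Q,\qquad\curl Q-K
\end{equation}
in powers of $\delta$. Apart from $\Delta\sqrt{a_L}$, every term contains a rapidly decaying factor, which absorbs the powers of $t$ coming from Taylor's formula. The terms of order zero vanish by \eqref{order0}. The terms of order $\delta$ vanish if
\begin{align*}
-\partial_t^2g^1+\big(|Q^0|^2+\kappa^2(3(f^0)^2-a(y))\big)g^1+2f^0Q^0\cdot Q^1&=S_1,\\
n\times\partial_tK^1+(f^0)^2Q^1+2f^0g^1Q^0&=S_2,\\
n\times\partial_tQ^1-K^1&=S_3 .
\end{align*}
Here the $S_k$ are determined by \eqref{order0} and are smooth in $(y,h)$ with values in $\mathcal S$. At $t=0$ we impose
\[
\partial_tg^1=-\partial_n\sqrt a(y),\qquad K^1_\tau=\nabla_\tau\phi_1(y).
\]

The normal components of the last two equations determine $Q^1\cdot n$ and $K^1\cdot n$ algebraically. They do not enter the first equation, since $Q^0$ is tangential. Eliminating $K^1_\tau$ turns the tangential part of the second equation into
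\[
-\partial_t^2Q^1_\tau+(f^0)^2Q^1_\tau+2f^0g^1Q^0=(S_2)_\tau+n\times\partial_tS_3,
\]
with $\partial_tQ^1_\tau(0)$ prescribed. After rescaling by $\sqrt{a(y)}$, the system for $(g^1,Q^1_\tau)$ is \eqref{lin}, and Lemma~\ref{lem:profile} solves it. With this choice, the expressions \eqref{three} are $O(\delta^2)$ uniformly in $\OL$, and $\partial_\nu f=0$.

\step3{The exterior field}
Extend $\curl Q$ outside $\OL$ by
\[
H_\ex+(h\nabla\phi_0+\delta\nabla\phi_1+\delta^2\nabla\phi_2)(\delta x).
\]
The normal components agree on $\partial\OL$, so (E) provides $A^0$. Extend $\phi_1$ smoothly into $\Omega$, and extend $\phi_0$ into $\Omega$ as $\widetilde\psi-\psi_\ex$. The latter extension is continuous across $\partial\Omega$. Set
\[
\Phi(x):=L(h\phi_0+\delta\phi_1)(\delta x),\qquad Y:=(h\nabla\widetilde\psi+\delta\nabla\phi_1)(\delta x)-K .
\]
The boundary values of $K^0$ and $K^1_\tau$ give $Y\times\nu=0$. In $\OL$ we have $r_2=-(\curl K+f^2Q)$ and $r_3=\curl Q-K$. Outside, $r_3=\delta^2\nabla\phi_2(\delta x)$. Since $\delta^4L^3=\delta$, this proves (iii). Property (ii) follows from the construction and Lemma~\ref{lem:ode}.
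\end{proof}

\subsection{Coercivity}

\begin{prop}\label{prop:coer}
As $L\to\infty$, uniformly over $(u,A)\in(H^1\cap L^\infty)(\OL,\C)\times H^1(\OL,\R^3)$,
\begin{equation}\label{coer}
\int_\OL Y\cdot\mu(u,A)\le(\vartheta+o(1))\int_\OL e_f(u,A).
\end{equation}
Likewise, for any $\vartheta\in(0,1)$ and any fixed $X\in C_c^\infty(\Omega,\R^3)$ with $|X|\le\vartheta\sigma a$, inequality \eqref{coer} holds with $(Y,f)$ replaced by $(X(\cdot/L),\sqrt{a_L})$.
\end{prop}

\begin{proof}
Fix $\varepsilon>0$.

\step1{Freezing the coefficients}
To each $z\in\overline\Omega$ we attach a relative neighborhood $U_z$, positively oriented coordinates on it, and model coefficients $(f_z,Y_z)$. The coordinates are dilated by $L$ to give coordinates on $LU_z$.

If $z\in\Omega$, we take $U_z\Subset\Omega$ and Cartesian coordinates with third axis along $\nabla\widetilde\psi(z)$. The model is $f_z:=\sqrt{a(z)}$ and $Y_z:=h\nabla\widetilde\psi(z)$.

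If $z\in\partial\Omega$, we take boundary normal coordinates with $x_1=t$, orthonormal at $z$, and with third axis along $\xi(z)$. The model is
\[
f_z:=\sqrt{a(z)}\,f_{H(z)}\big(\sqrt{a(z)}\,x_1\big),\qquad Y_z:=\Big(0,0,a(z)Z_{H(z)}\big(\sqrt{a(z)}\,x_1\big)\Big).
\]
Since $\partial_\nu\widetilde\psi=0$, this $Y_z$ equals $h\nabla\widetilde\psi(z)-K^0(z,x_1)$.

By Proposition~\ref{prop:approx}(ii), if $U_z$ is small and $L$ is large, then on $LU_z$ the metric, $f$ and $Y$ differ from the Euclidean metric, $f_z$ and $Y_z$ by at most $\varepsilon$. We pull back $A$ as a $1$-form, so that $\mu$ transforms as a $2$-form. Because $|\mu|\le2e$, the density $\vartheta e_f-Y\cdot\mu$ then differs from its Euclidean model $\vartheta e_{f_z}-Y_z\cdot\mu$ by at most $C\varepsilon e$. This includes the change of volume element, and $C$ is independent of $z$ and $\varepsilon$.

\step2{Slicing}
Dilate the coordinates by $\sqrt{a(z)}$. Drop from $e_{f_z}$ the nonnegative terms involving $D_3u$ and the first two components of $\curl A$. On each plane $\{x_3=\mathrm{const}\}$, the model density is then bounded below by $a(z)^2g$, where
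\[
g=\vartheta e-\frac{h|\nabla\widetilde\psi(z)|}{a(z)}\mu\quad\text{if }z\in\Omega,\qquad
g=\vartheta e_{f_{H(z)}}-Z_{H(z)}\mu\quad\text{if }z\in\partial\Omega .
\]
By \eqref{vartheta}, \eqref{sigma} and Proposition~\ref{prop:half}, both densities satisfy the hypothesis of Lemma~\ref{lem:loc}.

Take a finite smooth partition of unity $\{\chi_k\}$ on $\overline\Omega$ subordinate to the sets $U_z$. The function $\chi_k(\cdot/L)$ has Lipschitz constant at most $C_\varepsilon/L$. So Lemma~\ref{lem:loc} applies on almost every slice, with $d$ of order $\sqrt L$. Integrating over the slices gives
\[
\int\chi_k(x/L)\,(\vartheta e_f-Y\cdot\mu)\ge-C\varepsilon\int\chi_k(x/L)\,e-C_\varepsilon L^{-1/2}\int_\OL e .
\]
Sum over $k$ and use $e\le Ce_f$. Since $\varepsilon$ is arbitrary, \eqref{coer} follows.

The second assertion is proved in the same way, by covering $\supp X$ with interior neighborhoods. It uses only \eqref{sigma} and Lemma~\ref{lem:loc}.
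\end{proof}

\section{Proof of Theorem~\ref{thm:below}}\label{sec:below}

We split off the Meissner state by the method of Lassoued and Mironescu \cite{LM}, as is done for $\kappa\to\infty$ in \cite{SS,Rom,DRY}. For a weight $\rho$ we write
\[
F_\rho(u,A):=\int_\OL e_\rho(u,A)+\frac12\int_{\R^3\setminus\OL}|\curl A|^2 .
\]

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Let $(\uu,\Aa)$ be a minimizer, and write $\uu=fu$ and $\Aa=A^0+A$. Then $|u|\le C$.

\step1{The energy of the fluctuation}
In $\OL$,
\[
|\nabla_\Aa\uu|^2=|u|^2|\nabla f|^2+f\nabla f\cdot\nabla|u|^2+f^2\big(|\nabla_Au|^2-2Q\cdot j+|Q|^2|u|^2\big),
\]
where $j=j(u,A)$. Expand the other two terms of \eqref{GL} and integrate by parts, using $\partial_\nu f=0$. This gives
\begin{multline*}
GL(\uu,\Aa)-GL(f,A^0)=F_f(u,A)+\frac12\int_\OL r_1f(|u|^2-1)\\
-\int_\OL f^2Q\cdot j+\int_{\R^3}(\curl A^0-H_\ex)\cdot\curl A .
\end{multline*}
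Now insert the definitions of $r_2$ and $r_3$. The field $\nabla\Phi$ is orthogonal to $\curl A$. Since $Y\times\nu=0$, we also have $\int_\OL(\curl Y\cdot j+Y\cdot\curl A)=\int_\OL Y\cdot\mu$. Hence
\begin{multline*}
GL(\uu,\Aa)-GL(f,A^0)=F_f(u,A)-\int_\OL Y\cdot\mu\\
+\int_\OL\Big(\frac12r_1f(|u|^2-1)+r_2\cdot j\Big)+\int_{\R^3}r_3\cdot\curl A .
\end{multline*}
The left-hand side is nonpositive. By Propositions~\ref{prop:approx} and~\ref{prop:coer}, the right-hand side is at least $\frac{1-\vartheta}2F_f-C(F_f/L)^{1/2}$ for large $L$. Therefore
\begin{equation}\label{small}
F_f(u,A)\le C/L .
\end{equation}

\step2{Clearing-out}
Choose the gauge in which $A$ is divergence-free and $\|A\|_{L^6(\R^3)}\le C$. Write $\|\cdot\|_{(p)}$ for the supremum of the $L^p$ norms over the sets $B_1(x)\cap\OL$. Then $\|\Aa\|_{(6)}\le C$ and $\|\nabla\uu\|_{(2)}\le C$. The equation for $\uu$ reads
\[
-\operatorname{div}(\nabla\uu-i\Aa\uu)=-i\Aa\cdot\nabla_\Aa\uu+\kappa^2\uu(a_L-|\uu|^2),\qquad(\nabla\uu-i\Aa\uu)\cdot\nu=0 .
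\]
The local $W^{1,p}$ estimates for the Neumann Laplacian hold uniformly for $L\ge1$. The field $\Aa\uu$ is bounded in $\|\cdot\|_{(6)}$ and the right-hand side is bounded in $\|\cdot\|_{(3/2)}$, so $\|\nabla\uu\|_{(3)}\le C$. The right-hand side is then bounded in $\|\cdot\|_{(2)}$, and we obtain
\begin{equation}\label{W16}
\|\nabla\uu\|_{(6)}+\|\nabla_Au\|_{(6)}\le C .
\end{equation}

In particular, $u$ is uniformly H\"older continuous with exponent $\frac12$. If $|1-|u(x)||=s$ at some $x\in\overline\OL$, then $|1-|u||\ge s/2$ on $B_{cs^2}(x)\cap\OL$. This gives $cs^8\le F_f(u,A)$. By \eqref{small},
\begin{equation}\label{Linfty}
\|1-|u|\|_{L^\infty(\OL)}\le CL^{-1/8}.
\end{equation}
By Proposition~\ref{prop:approx}(ii) and the decay of $1-f_H$, we have $f=\sqrt{a_L}\,f_{H(y)}(\sqrt{a(y)}\,t)+O(1/L)$ and $f\ge c$. This proves \eqref{profile} and the lower bound on $|\uu|$.

We also record an estimate for the current $\mathsf j:=j(\uu,\Aa)$. We have
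\[
\mathsf j+\curl Y=f^2j(u,A)+f^2(1-|u|^2)Q+r_2 .
\]
Interpolating between \eqref{small} and \eqref{W16}, and using \eqref{Linfty}, we get
\begin{equation}\label{current}
\|\mathsf j+\curl Y\|_{(3)}=o(1).
\end{equation}

\step3{Uniqueness}
Let $(\uu v,\Aa+V)$ be a second minimizer. Step 2 applies to it as well, so $|v|\to1$ uniformly. As $\OL$ is simply connected, $v=|v|e^{i\varphi}$ with $\varphi\in H^1(\OL)$. Put $\alpha:=\nabla\varphi-V$, so that $j(v,V)=|v|^2\alpha$.

Expand the energy around $(\uu,\Aa)$ as in Step 1, this time testing the equation for $\uu$ with $\uu(|v|^2-1)$. We find
\[
0=F_{|\uu|}(v,V)+\int_\OL\mathsf j\cdot|v|^2\alpha+\int_{\R^3}(\HH-H_\ex)\cdot\curl V .
\]
By the Euler--Lagrange equation for $\Aa$, the last integral equals $\int_\OL\mathsf j\cdot V$. The same equation shows that $\mathsf j$ is orthogonal to gradients in $\OL$, so this is $-\int_\OL\mathsf j\cdot\alpha$. The field $\curl Y$ is also orthogonal to gradients, because $Y\times\nu=0$. Hence
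\[
\int_\OL Y\cdot\mu(v,V)=\int_\OL\curl Y\cdot(|v|^2-1)\alpha .
\]
Combining these identities,
\[
0=F_{|\uu|}(v,V)-\int_\OL Y\cdot\mu(v,V)+\int_\OL(\mathsf j+\curl Y)\cdot(|v|^2-1)\alpha .
\]
By \eqref{Linfty} and Proposition~\ref{prop:coer}, the first two terms add up to at least $(1-\vartheta-o(1))F_f(v,V)$. For the third, apply the H\"older and Sobolev inequalities on unit balls and sum. By \eqref{current}, its absolute value is at most
\[
o(1)\,\big\||v|^2-1\big\|_{H^1(\OL)}\|\alpha\|_{L^2(\OL)}\le o(1)F_f(v,V).
\]
So $F_f(v,V)=0$ for large $L$. Thus $\curl V=0$ in $\R^3$, $|v|=1$ and $\nabla_Vv=0$, which means that the two minimizers are gauge equivalent.
\end{proof}

\section{Proofs of Theorems~\ref{thm:above} and~\ref{thm:main}}\label{sec:above}

Only the volume order of the energy matters here, so the reference state can be a perfect diamagnet. Its field $H^\dia$ equals $0$ in $\OL$ and $h(H_0+\nabla\phi_0)(x/L)$ outside, and it is divergence-free. Set
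\[
E^\dia:=\frac12\int_{\R^3}|H^\dia-H_\ex|^2,\qquad
\ee:=\frac12|\nabla_\Aa\uu|^2+\frac{\kappa^2}4(a_L-|\uu|^2)^2+\frac12|\HH|^2 .
\]
Let $\widetilde\psi$ be any smooth extension of $\psi$, and let $X_L:=h\nabla\widetilde\psi(\cdot/L)$. As in Step 3 of Proposition~\ref{prop:approx}, the field $H^\dia-H_\ex+X_L\mathbf 1_\OL$ is a gradient in $L^2(\R^3)$. It is therefore orthogonal to $\HH-H^\dia$. This gives, for every admissible pair,
\begin{equation}\label{macro}
GL(\uu,\Aa)-E^\dia=\int_\OL(\ee-X_L\cdot\HH)+\frac12\int_{\R^3\setminus\OL}|\HH-H^\dia|^2 .
\end{equation}

\begin{prop}[A bundle of vortex lines]\label{prop:upper}
If $h\mathrm R>\sigma$, there is $c>0$ such that $\min GL\le E^\dia-cL^3$ for all large $L$.
\end{prop}

\begin{proof}
We place a dilute lattice of vortex lines around a nearly optimal curve.

\step1{The curve and the cross-section}
By \eqref{RM} and approximation, there is a smooth embedded arc $\Gamma$ from $y_0\in\partial\Omega$ to $y_1\in\partial\Omega$, orthogonal to $\partial\Omega$ at its ends and otherwise contained in $\Omega$, such that
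\[
h\big(\psi(y_1)-\psi(y_0)\big)>\sigma\int_\Gamma a\,ds .
\]
By \eqref{sigma}, there is a planar configuration $(u_0,A_0)$ with energy $E$ and total vorticity $m_0>0$ such that
\begin{equation}\label{gain}
c_1:=m_0h\big(\psi(y_1)-\psi(y_0)\big)-E\int_\Gamma a\,ds>0 .
\end{equation}

We may assume that its energy density has compact support. Indeed, cut it along two distant vertical lines of small energy and extend it by Lemma~\ref{lem:ext}, and then do the same along two horizontal lines. This changes $E$ and $m_0$ as little as we wish. With compact support, $m_0=\int\curl A_0$. In a divergence-free gauge, $A_0\in H^1_\loc$ and the pair is smooth outside that support.

\step2{The competitor in the sample}
There is a smooth map $\Pi:\overline\Omega\to\R^2$ with $\Pi^{-1}(0)=\Gamma$ such that, on $\Gamma$, we have $D\Pi\,D\Pi^T=aI$ and $\nabla\Pi_1\times\nabla\Pi_2$ points along $\Gamma$. Near $\Gamma$ one takes $\sqrt a$ times normal coordinates. The direction of this map extends to $\overline\Omega\setminus\Gamma$, because the only obstruction lies in $H^2(\overline\Omega,\Z)=0$.

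Let $r>0$ be small and $d$ be large. Translate $(u_0,A_0)$ to each of the
\[
N=(\pi r^2d^{-2}+o(1))L^2
\]
points of $d\Z^2\cap B_{rL}$. Multiply the order parameters and add the potentials. The energy densities of the translates have disjoint supports, so they simply add. Let $(u,A)$ be the pullback of this planar configuration by $x\mapsto L\Pi(x/L)$, and set $(\uu,\Aa):=(\sqrt{a_L}\,u,A)$ in $\OL$.

On $\{|\Pi|<2r\}$ we have $D\Pi\,D\Pi^T=aI+O(r)$, and the level sets of $\Pi$ are arcs within $O(r)$ of $\Gamma$ in $C^1$. The coarea formula gives
\begin{align*}
\int_\OL\ee&=NL\Big(E\int_\Gamma a\,ds+O(r)\Big)+O(L^2),\\
\int_\OL X_L\cdot\HH&=NL\Big(m_0h\big(\psi(y_1)-\psi(y_0)\big)+O(r)\Big),
\end{align*}
where the terms $O(r)$ are uniform in $d$. By \eqref{gain}, we can fix $r$ so that the difference of the two integrals is at most $-\frac12c_1NL+O(L^2)$.

\step3{The exterior field}
The normal trace $b_L(y):=\HH(Ly)\cdot\nu(y)$ is bounded in $L^2(\partial\Omega)$. By periodic averaging, it converges weakly to
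\[
m_0d^{-2}\,\mathbf 1_{\{|\Pi|<r\}}\,(\nabla\Pi_1\times\nabla\Pi_2)\cdot\nu .
\]
The convergence is therefore strong in $H^{-1/2}(\partial\Omega)$. Let $\phi$ be the decaying harmonic function outside $\Omega$ with $\partial_\nu\phi=b_L$. Extend $\HH$ by $H^\dia+\nabla\phi(\cdot/L)$, and extend $\Aa$ by (E). The last term of \eqref{macro} is at most $(Cd^{-4}+o(1))L^3$. Altogether,
\[
GL(\uu,\Aa)-E^\dia\le\big(-\tfrac\pi2c_1r^2d^{-2}+Cd^{-4}+o(1)\big)L^3 ,
\]
and it remains to fix $d$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
Let $(\uu,\Aa)$ be a minimizer, in a gauge in which it is smooth inside $\OL$. Put $u:=\uu/\sqrt{a_L}$ and $\mu:=\mu(u,\Aa)$.

\step1{From the field to the vorticity}
Compare with the pair given by $\sqrt{a_L}$ and a potential of $H^\dia$ that vanishes in $\OL$. By \eqref{macro},
\begin{equation}\label{apriori}
\int_\OL\ee\le\int_\OL X_L\cdot\HH+CL,\qquad\text{and hence}\qquad\int_\OL\ee\le CL^3 .
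\end{equation}
Since $|\nabla a_L|\le C/L$, it follows that $\int_\OL e_{\sqrt{a_L}}(u,\Aa)=\int_\OL\ee+O(L^2)$.

Given $\varepsilon>0$, take $\chi\in C_c^\infty(\Omega,[0,1])$ with $|\Omega\cap\{\chi\ne1\}|\le\varepsilon^2$, and set $X:=\chi h\nabla\widetilde\psi$. We use $\HH=\mu-\curl j(u,\Aa)$ and integrate by parts. On the set where $\chi\ne1$ we use the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{Htomu}
\int_\OL X_L\cdot\HH\le\int_\OL X(x/L)\cdot\mu+C\varepsilon L^3+C_\varepsilon L^2 .
\end{equation}

\step2{Proof of (a) and (b)}
Suppose $h\mathrm R<\sigma$. By Lemma~\ref{lem:cal}, we can choose $\widetilde\psi$ with $h|\nabla\widetilde\psi|\le\vartheta\sigma a$ for some $\vartheta\in(0,1)$. The second part of Proposition~\ref{prop:coer}, together with \eqref{apriori} and \eqref{Htomu}, yields
\[
(1-\vartheta)\int_\OL\ee\le C\varepsilon L^3+o(L^3).
\]
As $\varepsilon$ is arbitrary, (a) follows.

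Suppose $h\mathrm R>\sigma$. Then Proposition~\ref{prop:upper} and \eqref{macro} give
\begin{equation}\label{deficit}
\int_\OL X_L\cdot\HH\ge\int_\OL\ee+cL^3 ,
\end{equation}
which proves (b).

\step3{Proof of (c)}
Choose $\widetilde\psi$ with $|\nabla\widetilde\psi|\le2\mathrm Ra$. Take a finite partition of unity $\{\chi_k\}$ and numbers $a_k\ge\min a$ such that $a_k\le a\le2a_k$ near $\supp\chi_k$. For $l=1,2,3$, let $\mathbb D_{kl}(x)$ be the disc with center $x$ and radius $a_k^{-1/2}$ that is orthogonal to the $l$-th axis. Let $\bar\mu_{kl}(x)$ be the mean of $\mu_l$ over this disc. Since $\int_\OL|\mu|\le CL^3$, Fubini's theorem gives
\begin{equation}\label{average}
\int_\OL X(x/L)\cdot\mu=\sum_{k,l}\int(\chi_kX_l)(x/L)\,\bar\mu_{kl}(x)\,dx+O(L^2).
\end{equation}

Let $\mathcal N$ be the set of points of $\OL$ within distance $(\min a)^{-1/2}$ of a zero of $\uu$. For $x\notin\mathcal N$, apply Lemma~\ref{lem:disc} after a dilation by $\sqrt{a_k}$. It bounds $a_k|\bar\mu_{kl}(x)|$ by $C_*\kappa^{-1/2}$ times the sum of the means of $e_{\sqrt{a_L}}(u,\Aa)$ over $\mathbb D_{kl}(x)$ and over its boundary. Also $|X|\le4h\mathrm Ra_k$ on $\supp\chi_k$. By Fubini's theorem again, the points outside $\mathcal N$ contribute to \eqref{average} at most
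\[
\frac{h\mathrm R}{c_0\sqrt\kappa}\int_\OL\ee+O(L^2)
\]
for some absolute constant $c_0>0$. This defines $c_0$.

By Stokes' theorem, $|\bar\mu_{kl}(x)|$ is at most the mean of $|\HH|$ over the disc plus $C$ times the mean of $|j(u,\Aa)|$ over its boundary. So $\bar\mu_{kl}$ has $L^2$ norm at most $CL^{3/2}$ on the support of $(\chi_kX)(\cdot/L)$. The points of $\mathcal N$ therefore contribute at most $C|\mathcal N|^{1/2}L^{3/2}$.

Now assume $\sigma<h\mathrm R\le c_0\sqrt\kappa$. Combining these two bounds with \eqref{Htomu} and \eqref{deficit}, we obtain
\[
cL^3\le C|\mathcal N|^{1/2}L^{3/2}+C\varepsilon L^3+C_\varepsilon L^2 .
\]
Fixing $\varepsilon$ small gives $|\mathcal N|\ge cL^3$ for large $L$. By Vitali's covering lemma, the same holds for the $1$-neighborhood of the zero set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa\ge\kappa_0$. Then $\sigma_*=\sigma$, and $\mathrm M\le\mathrm R$, so Theorem~\ref{thm:below} applies to every $h_1<\sigma/\mathrm R$. Hence $\liminf H_{c_1}(L)\ge\sigma/\mathrm R$.

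By \eqref{kappa0}, Theorem~\ref{thm:above}(c) applies to every $h$ slightly larger than $\sigma/\mathrm R$. For such $h$, all minimizers have zeros once $L$ is large. Hence $\limsup H_{c_1}(L)\le\sigma/\mathrm R$.
\end{proof}

\end{document}
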